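\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\E}{\mathbb E}\newcommand{\bP}{\mathbb P}
\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\var}{var}\DeclareMathOperator{\osc}{osc}

\title{Almost Sure Invariance Principle without a Rate of Mixing:\\ Random Distance Expanding Maps and Ibragimov's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
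\maketitle

\begin{abstract}
We prove that $\psi$-mixing, however slow, and a finite second moment imply that the asymptotic variance exists and that the weak and the almost sure invariance principles hold. This establishes the conjectures of Ibragimov and Iosifescu for $\psi$-mixing sequences. The result is quenched, and it applies to random distance expanding shifts whose potentials only satisfy a distortion condition. For $\varphi$-mixing sequences we find the exact rate under which the same conclusions hold, namely $\sum_n\varphi(n)/(n\sqrt{\log n})<\infty$.
\end{abstract}

\section{Introduction}

This paper asks how little decay of correlations is needed for the central limit theorem (CLT) and the almost sure invariance principle (ASIP). Our main result is that for $\psi$-mixing, the kind of mixing produced by expansion and bounded distortion, no rate is needed at all.

For random expanding maps, Kifer \cite{Kifer} obtained quenched limit theorems by inducing on a set of environments where the system mixes fast enough. Dragi\v cevi\'c and Hafouta \cite{DH} combined inducing with Gou\"ezel's method \cite{Go}. They proved a quenched ASIP for the distance expanding maps of \cite{MSU}, allowing the decay of correlations to be nonuniform in the environment, provided that the induced observable has $p\ge6$ moments. We refer to \cite{DHS,Haf,DoH} for later developments. In \cite{DH} and in these later works the decay is exponential along good times, and the proofs depend on this.

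Whether the rate can be dispensed with is an old question, already for stationary sequences. Ibragimov \cite{IL} conjectured that the CLT holds for every centered stationary $\varphi$-mixing sequence with finite variance whose partial sums satisfy $\Var(S_n)\to\infty$. Iosifescu \cite{Ios} conjectured the same for the weak invariance principle. The CLT is true if there are $2+\delta$ moments \cite{I62}; see \cite{BP98} for strong approximations without rates under such assumptions. With two moments, Ibragimov \cite{I75} proved the CLT when $\sum_j\rho(2^j)<\infty$. This covers $\sum_j\psi(2^j)<\infty$ and $\sum_j\varphi^{1/2}(2^j)<\infty$, and Shao \cite{Shao} proved the ASIP under the latter condition. Peligrad \cite{Pel} showed that both conjectures hold whenever $\liminf\Var(S_n)/n>0$. Bradley \cite{B80,B87} showed that for $\rho$-mixing the rate cannot be dropped. To our knowledge the conjectures were open for $\psi$-mixing sequences, and it was not known that their variance grows linearly, even if they are bounded.

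We prove three results. First, if a finite sequence has a small $\psi$-coefficient $\psi$ across every cut, then the variance of its sum equals the sum of the variances up to a factor $1+O(\psi)$, regardless of the length (Theorem~\ref{T1}). Second, every $\psi$-mixing process in an ergodic random environment has an asymptotic variance, which vanishes only for coboundaries, and it satisfies the quenched invariance principles (Theorem~\ref{T2}). This gives the two conjectures for $\psi$-mixing, the ASIP for every potential with the Bowen property on a mixing subshift of finite type, and a quenched ASIP for random shifts (Theorem~\ref{T3}). Third, for $\varphi$-mixing the conclusions hold if $\sum_n\varphi(n)/(n\sqrt{\log n})<\infty$, and the CLT can fail under any weaker rate (Theorem~\ref{T4}). For rates $(\log n)^{-a}$, the known sufficient condition $a>2$ is thus replaced by the sharp condition $a>1/2$.

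The idea behind Theorem~\ref{T1} is that the correlations at different scales add up, and $\psi$ bounds their sum. We multiply test functions, one for each scale, into a single nonnegative weight. The obstacle is that the small scale factors might select rare events on which the large scale correlations disappear. We overcome it by placing each factor at a random position inside the next one. The weight is then a multiplicative cascade, and it stays bounded in $L^2$ as in the theory of Kahane and Peyri\`ere \cite{KP}. The passage to the ASIP uses classical devices, namely Ottaviani's inequality, the truncation of \cite{HW} and conditional quantile coupling \cite{BP79}.

Our counterexample follows the layered scheme of \cite{B80,B87}, with rare jumps and almost complete cancellation. We also recall, without having been able to verify it, a 2026 announcement of a computer-found counterexample to the $\varphi$-mixing conjecture, in which bounded feedback is hidden in Gaussian noise. We claim no priority for that mechanism or for the mere existence of a counterexample. What is new in Theorem~\ref{T4} is the exact rate.

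We stress that our error term in the ASIP is Strassen's $o(\sqrt{n\log\log n})$, rather than the power of $n$ obtained in \cite{DH}. With only two moments this cannot be improved, even for independent variables \cite{Maj}.

\section{Random distance expanding maps}

For $\sigma$-algebras $\cA,\cB$ in a probability space, let
\[
\psi(\cA,\cB)=\sup\Big|\frac{P(A\cap B)}{P(A)P(B)}-1\Big|,\qquad \varphi(\cA,\cB)=\sup|P(B|A)-P(B)|,
\]
where $A\in\cA$ and $B\in\cB$ have positive measure. Let $\rho(\cA,\cB)$ be the maximal correlation between $L^2(\cA)$ and $L^2(\cB)$. We recall (see \cite{B05}) that $\varphi\le\psi$, $\rho\le\psi$ and $\rho\le2\sqrt\varphi$. For nonnegative functions $G,H$ that are $\cA$- and $\cB$-measurable respectively,
\begin{equation}\label{psi}
|\E[GH]-\E G\,\E H|\le\psi(\cA,\cB)\,\E G\,\E H .
\end{equation}

Let $\sigma$ be an invertible ergodic transformation of a probability space $(\Om,\bP)$, and let $\mathbb S$ be a Polish space. A \emph{process in random environment} is a measurable family of probability measures $\mu_\om$ on $\mathbb S^{\mathbb N_0}$ such that the left shift $f$ maps $\mu_\om$ to $\mu_{\sigma\om}$. The skew product $F(\om,y)=(\sigma\om,fy)$ preserves the measure $d\mu=d\mu_\om(y)\,d\bP(\om)$. We denote by $\psi(n)$ the essential supremum in $\om$ and the supremum in $k$ of the $\psi$-coefficient, under $\mu_\om$, between $(y_i)_{i\le k}$ and $(y_i)_{i\ge k+n}$. We define $\varphi(n)$ likewise. When $\Om$ is a single point, these are the usual coefficients of a stationary sequence.

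We call a real function $X(\om,y)$ \emph{admissible} if $X=\sum_{w\ge1}X^{[w]}$, where
\begin{itemize}
\item $X^{[w]}(\om,\cdot)$ depends only on $y_0,\dots,y_{w-1}$ and has zero $\mu_\om$-mean;
\item $X^{[1]}\in L^2(\mu)$, and $\|X^{[w]}\|_\infty\le C\vartheta^w$ for $w\ge2$, with some $\vartheta<1$.
\end{itemize}
We write $X_k=X\circ F^k$ and $S_n=\sum_{k<n}X_k$.

Let us now describe the maps. Take a measurable $d\colon\Om\to\{2,3,\dots\}$, and let $\cE_\om=\prod_{k\ge0}\{1,\dots,d(\sigma^k\om)\}$, with the metric $2^{-\min\{k:x_k\ne x_k'\}}$. The shifts $f_\om\colon\cE_\om\to\cE_{\sigma\om}$ are distance expanding, and they code, for instance, random expanding circle maps. Let $\var_ku$ be the largest oscillation of $u$ on a cylinder of length $k$. We take a measurable potential $\Phi_\om\colon\cE_\om\to\mathbb R$ with Birkhoff sums $S_n^\om\Phi=\sum_{j<n}\Phi_{\sigma^j\om}\circ f_\om^j$, and we assume the random version of Walters' distortion condition \cite{Wal}:
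\begin{equation}\label{W}
V_\om(k):=\sup_{n\ge1}\var_{n+k}\big(S_n^{\sigma^{-n}\om}\Phi\big)\quad\text{satisfies}\quad V_\om(0)<\infty,\quad\lim_{k\to\infty}V_\om(k)=0\quad\text{a.s.}
\end{equation}
H\"older potentials as in \cite{DH} satisfy \eqref{W} with exponential convergence. Here the convergence may be arbitrarily slow.

\subsection{Transfer operators}

Let $\cL_\om u(x)=\sum_ae^{\Phi_\om(ax)}u(ax)$ for $x\in\cE_{\sigma\om}$. We suppose that the potential is normalized, so that $\cL_\om\mathbf 1=\mathbf 1$. We also suppose that $(\nu_\om)$ is a measurable family of probability measures on $\cE_\om$ with $\cL_\om^*\nu_{\sigma\om}=\nu_\om$.

Let $\chi_\om\colon\cE_\om\to\mathbb R$ be a measurable observable with $\nu_\om(\chi_\om)=0$. We assume that $\var_k\chi_\om\le H_\om2^{-\alpha k}$ for $k\ge1$, where $\alpha>0$ and $\log^+H\in L^1(\bP)$. Then $Q_\om=\sum_{j\ge1}H_{\sigma^{-j}\om}2^{-\alpha j}$ is a.s.\ finite. By Egorov's theorem there are a set $E$ of positive measure, a constant $C_0$ and finite numbers $w_k\downarrow0$ such that
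\begin{equation}\label{E}
Q_\om\le C_0\quad\text{and}\quad V_\om(k)\le w_k\qquad\text{for all }\om\in E,\ k\ge0 .
\end{equation}
Let $m_1(\om)$ be the first return time to $E$, and let $\iota\om=\sigma^{m_1(\om)}\om$. For $\om\in E$, cut $x\in\cE_\om$ into words $y_0,y_1,\dots$ at the successive return times. Under $\nu_\om$ these words form a process in random environment over $(E,\iota)$, which we call the \emph{induced process}.

\begin{lemma}\label{Lind}
The induced process satisfies $\psi(n)\to0$. If $\hat\chi_\om=S^\om_{m_1(\om)}\chi$ is square integrable, then it is admissible.
\end{lemma}

\begin{proof}
Condition on $y_0,\dots,y_k$. Let $u_n$ be the density of the conditional law of $(y_i)_{i>k+n}$ with respect to its unconditional law. It suffices to show that $\osc u_n\to0$ uniformly.

The function $u_n$ is a positive combination of functions $x\mapsto\exp(S^\om_{|a|}\Phi(ax))$, where the word $a$ ends at a return time. Hence $\var_l\log u_n\le w_l$. Since $u_n$ has integral one, we get $u_n\le e^{w_0}$ and $\var_lu_n\le e^{w_0}w_l$.

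Next, $u_{n+l}(x)=\sum_ap_x(a)u_n(ax)$. Here the words $a$ have length at least $l$, and the $p_x$ are probability vectors with $p_x\ge e^{-w_0}p_{x'}$ for all $x,x'$. Therefore
\[
\osc u_{n+l}\le(1-e^{-w_0})\osc u_n+e^{w_0}w_l .
\]
As $\osc u_n$ is nonincreasing, we obtain $\osc u_n\le e^{w_0}(1-e^{-w_0})^{\lfloor n/l\rfloor}+e^{2w_0}w_l$ for every $l$. This proves the first claim.

If two points share $y_0,\dots,y_{w-1}$, their values of $\hat\chi_\om$ differ by at most $Q_{\iota\om}2^{-\alpha(w-1)}$. So we may take for $X^{[w]}$ the martingale differences of $\hat\chi_\om$ along $y_0,y_1,\dots$
\end{proof}

\section{A variance inequality for $\psi$-mixing sequences}

The following inequality is the heart of the paper. It involves no stationarity.

\begin{theorem}\label{T1}
There are absolute constants $\psi_0>0$ and $C_1$ with the following property. Let $X_1,\dots,X_n\in L^2$. Suppose that for every $k$ the $\psi$-coefficient between $(X_i)_{i\le k}$ and $(X_i)_{i>k}$ is at most $\psi\le\psi_0$. Then
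\[
\Big|\Var\Big(\sum_kX_k\Big)-\sum_k\Var(X_k)\Big|\le C_1\psi\sum_k\Var(X_k).
\]
\end{theorem}

\begin{remark}
Repeated halving gives $\Var(\sum X_k)\le n^{C\psi}\sum\Var(X_k)$. For $\rho$-mixing a loss of this type really occurs. The content of Theorem~\ref{T1} is that the constant does not depend on $n$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{T1}]
By approximation we may assume that each $X_k$ takes finitely many values and that $v_k=\Var(X_k)>0$. We divide the proof into five steps.

\emph{First step: a change of time.} Divide $[0,\ell_*)$, where $\ell_*=\sum v_k$, into consecutive intervals of lengths $v_k$. Place $X_k$ at the midpoint $x_k$ of the $k$-th interval. Repeat this arrangement with period $\ell_*$, using independent copies. For $I\subset\mathbb R$ let $\cA_I$ be generated by the variables placed in $I$. The $\psi$-coefficient across every cut is still at most $\psi$. For $0<g\le L$ set
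\[
r_t(g,L)=\rho\big(\cA_{[t-L,t-g]},\cA_{[t+g,t+L]}\big),\qquad r(g,L)=\frac1{\ell_*}\int_0^{\ell_*}r_t(g,L)\,dt\le\psi .
\]
In the next three steps we prove that
\begin{equation}\label{key}
\sum_{j\in\mathbb Z}r(2^j,2^{j+4})\le C\psi .
\end{equation}

\emph{Second step: the cascade.} Put $\eta=1/400$. Choose a large power of two $\Gamma$ and a small $\psi_0$ so that
\begin{equation}\label{const}
3\psi_0e^{4\psi_0}+128/\Gamma\le\eta^2e^{-4\psi_0}.
\end{equation}
Consider finitely many scales $(g_m,L_m)$ with $L_m\ge4g_m$ and $g_{m+1}\ge\Gamma L_m$.

We work with pairs $(y,y')$ of sample points, under two measures. Under the \emph{diagonal} measure, $y'=y$. Under the \emph{product} measure, $y$ and $y'$ are independent. A function is \emph{supported in $I$} if it is $\cA_I\otimes\cA_I$-measurable. Under either measure, \eqref{psi} holds with $(1+\psi)^2-1\le3\psi$ in place of $\psi$, for nonnegative functions supported on opposite sides of a cut.

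Fix a sign $\pm$. For the sign $+$, let $\E^a$ be the diagonal expectation and $\E^b$ the product expectation. For the sign $-$, exchange them. Let $\kappa^\pm_{m,t}\ge0$ be the maximum of $\pm\Cov(U,V)$ over nonnegative $U,V$ of $L^2$-norm at most one that are measurable with respect to $\cA_{[t-L_m,t-4g_m]}$ and $\cA_{[t+4g_m,t+L_m]}$ respectively. Splitting functions into positive and negative parts shows that
\begin{equation}\label{pm}
r_t(4g_m,L_m)\le2\kappa^+_{m,t}+2\kappa^-_{m,t}.
\end{equation}
Choose maximizers $U,V$ that are piecewise constant in $t$ and compatible with the periodicity. Put $u=1+U(y)$ and $v=1+V(y')$. Then
\begin{equation}\label{gain}
\E^a[uv]-\E^b[uv]=\kappa^\pm_{m,t},\qquad1\le\E^a[uv],\,\E^b[uv]\le4 .
\end{equation}
Starting from $W_{0,t}=1$, define
\[
Z_{m,t}=\frac1{2g_m}\int_{t-g_m}^{t+g_m}W_{m-1,s}\,ds,\qquad W_{m,t}=\frac{uvZ_{m,t}}{\E^b[uvZ_{m,t}]},\qquad R_{m,t}=\E^aW_{m,t}.
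\]
Thus $\E^bW_{m,t}=\E^bZ_{m,t}=1$. The function $Z_{m,t}$ is supported in $[t-2g_m,t+2g_m]$, and $W_{m,t}$ is supported in $[t-L_m,t+L_m]$.

By induction, $W_{m,t}$ is an average of nonnegative products $G(y)H(y')$. In each product, $G$ is $\cA_{(-\infty,s)}$-measurable and $H$ is $\cA_{(s,\infty)}$-measurable for some $s\in[t-2g_m,t+2g_m]$. Applying \eqref{psi} once to each product, we get
\begin{equation}\label{Rbound}
|\log R_{m,t}|\le2\psi ,
\end{equation}
however many scales there are.

We claim that under both measures
\begin{equation}\label{L2}
\Var(Z_{m,t})\le\eta^2(\E Z_{m,t})^2\quad\text{and}\quad\|W_{m,t}\|_2\le8 .
\end{equation}
For $m=1$ the first bound is trivial. For $m>1$ assume the second bound at level $m-1$. The covariance of $W_{m-1,s}$ and $W_{m-1,s'}$ is at most $3\psi e^{4\psi}$ if $|s-s'|>2L_{m-1}$. For the remaining pairs, whose proportion is at most $2/\Gamma$, it is at most $64$. Since $\E Z_{m,t}\ge e^{-2\psi}$, the first bound follows from \eqref{const}.

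For the second bound, note that $u$, $Z_{m,t}$ and $v$ have consecutive disjoint supports. Hence $\|uvZ_{m,t}\|_2\le4(1+\psi)^2\|Z_{m,t}\|_2\le8$. The denominator of $W_{m,t}$ is at least $1$ because $u,v\ge1$. This proves \eqref{L2}.

\emph{Third step: the gain at one scale.} We drop the indices $m,t$ and put $\tilde Z=Z-\E Z$. Let
\[
r'=r_{t-3g}(g,2L),\qquad r''=r_{t+3g}(g,2L).
\]
The number $r'$ bounds the maximal correlation between $[t-L,t-4g]$ and $[t-2g,t+L]$. The number $r''$ bounds that between $[t-2g,t+2g]$ and $[t+4g,t+L]$. Under the diagonal measure,
\[
|\E[uv\tilde Z]|=|\Cov(u,\tilde Zv)+\E u\,\Cov(\tilde Z,v)|\le3(r'+r'')\|\tilde Z\|_2 .
\]
Under the product measure we may replace $u$ and $v$ in $\E[uv\tilde Z]$ by their conditional expectations given $\cA_{[t-2g,t+2g]}$. These lie within $r'$ and $r''$ of constants in $L^2$, so the same bound holds.

By \eqref{L2}, under both measures $\E[uvZ]/\E Z$ is within $3\eta(r'+r'')$ of $\E[uv]$. Both numbers are at least $1$, so their logarithms are equally close. Together with \eqref{gain}, this gives
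\[
\log R_{m,t}\ge\log\E^aZ_{m,t}+\tfrac14\kappa_{m,t}^\pm-6\eta(r'+r'').
\]
By Jensen's inequality, $\log\E^aZ_{m,t}$ is at least the average of $\log R_{m-1,s}$ over $|s-t|\le g_m$. We now average $t$ over a period and sum over $m$. The logarithms telescope, and \eqref{Rbound} bounds the last one. Doing this for both signs and using \eqref{pm}, we obtain
\begin{equation}\label{rec}
\sum_mr(4g_m,L_m)\le32\psi+192\eta\sum_mr(g_m,2L_m)\le32\psi+\tfrac12\sum_mr(g_m,2L_m).
\end{equation}

\emph{Fourth step: removing the error term.} Fix $J$, and for $i\ge0$ let $D(i)=\sum_{|j|\le J}r(2^j,2^{j+i})$. Split the indices $j$ into residue classes modulo $i+2+\log_2\Gamma$. In each class, \eqref{rec} applies with $4g=2^j$ and $L=2^{j+i}$. Then $(g,2L)=(2^{j-2},2^{(j-2)+i+3})$, and so
\[
D(i)\le C(i+1)\psi+\tfrac12D(i+3).
\]
Since $D(i)\le(2J+1)\psi$ for all $i$, iteration gives $D(4)\le C\psi$ with $C$ independent of $J$. This proves \eqref{key}.

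\emph{Fifth step: summing the covariances.} Let $K$ be the largest ratio $\Var(\sum X_k)/\sum v_k$ over intervals of indices. For $k<l$, consider the largest dyadic scale $\ell$ at which $x_k$ and $x_l$ lie in distinct nonadjacent dyadic intervals $I$ and $I'$. The gap between $I$ and $I'$ is $\ell$ or $2\ell$. All pairs of points in $I\times I'$ lead to the same $(I,I')$, so we have partitioned the pairs $k<l$.

Since $x_l-x_k\ge(v_k+v_l)/2$, every variable placed in $I$ or $I'$ has variance at most $8\ell$. Hence the variances in each of the two intervals add up to at most $9\ell$. The covariance of the two corresponding sums is therefore at most $9K\ell\,\rho(\cA_I,\cA_{I'})$ in absolute value.

We have $\rho(\cA_I,\cA_{I'})\le r_t(\ell/4,4\ell)$ whenever $t$ lies in the middle half of the dyadic interval that follows $I$. Such $t$ belong to $[0,\ell_*]$, and each is used at most twice at a given scale. By \eqref{key},
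\[
\Big|\Var\Big(\sum_kX_k\Big)-\ell_*\Big|\le CK\ell_*\sum_jr(2^j,2^{j+4})\le CK\psi\,\ell_* .
\]
The same argument applies to every interval of indices. Hence $K\le1+CK\psi$, and $K\le2$ if $\psi_0$ is small enough. The theorem follows.
\end{proof}

\section{Main result}

We say that an observable satisfies the \emph{quenched invariance principles} if there is $\Sigma\ge0$ such that, for $\bP$-a.e.\ $\om$, the following hold under the fibre measure:
\begin{itemize}
\item[(I)] $n^{-1/2}S_{\lfloor nt\rfloor}$, $t\in[0,1]$, converges in law to $\Sigma W_t$, where $W$ is a standard Brownian motion;
\item[(II)] there is a coupling of $(S_n)$ with $W$ such that $|S_n-\Sigma W_n|=o(\sqrt{n\log\log n})$ a.s.
\end{itemize}

\begin{theorem}\label{T2}
Suppose that a process in random environment satisfies $\psi(n)\to0$, and let $X$ be admissible. Then $n^{-1}\Var_{\mu_\om}(S_n)$ converges a.s.\ to a constant $\Sigma^2<\infty$, and \emph{(I)} and \emph{(II)} hold with this $\Sigma$. Moreover, $\Sigma=0$ if and only if $X=u-u\circ F$ for some $u\in L^2(\mu)$.
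\end{theorem}

Taking $\Om$ to be a point, we obtain the conjectures of Ibragimov and Iosifescu for $\psi$-mixing.

\begin{corollary}
Let $(X_k)$ be a centered, strictly stationary, $\psi$-mixing sequence with $\E X_0^2<\infty$ and $\Var(S_n)\to\infty$. Then $\Var(S_n)/n\to\Sigma^2\in(0,\infty)$, and \emph{(I)} and \emph{(II)} hold.
\end{corollary}

\begin{corollary}
Let $\Phi$ be a continuous potential on a topologically mixing subshift of finite type, with the Bowen property $\sup_n\var_nS_n\Phi<\infty$. Under its equilibrium state, every centered H\"older observable satisfies the conclusions of Theorem~\ref{T2}.
\end{corollary}

\begin{proof}
The equilibrium state has the Gibbs property \cite{Bow}. Hence $C^{-1}\le P(A\cap B)/(P(A)P(B))\le C$ for past events $A$ and future events $B$ separated by a fixed gap. The lower bound makes the tail $\sigma$-algebra trivial, so the shift is mixing. By Bradley's theorem \cite{B83}, a mixing stationary sequence with these two bounds is $\psi$-mixing. H\"older observables are admissible as in Lemma~\ref{Lind}.
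\end{proof}

\begin{theorem}\label{T3}
Consider a random shift and an observable $\chi$ as in Section~2, with a potential satisfying \eqref{W}. Suppose that, for some set $E$ as in \eqref{E},
\begin{equation}\label{mom}
\int_E\int\max_{j\le m_1(\om)}|S_j^\om\chi|^2\,d\nu_\om\,d\bP(\om)<\infty .
\end{equation}
Then $\chi$ satisfies the quenched invariance principles. We have $\Sigma=0$ if and only if $\hat\chi$ is an $L^2$ coboundary for the induced system.
\end{theorem}

\begin{remark}
In \cite{DH} the potential is H\"older, and $\om\mapsto\|S^\om_{m_1(\om)}\chi\|_\infty$ is required to lie in $L^p(\Om)$ for some $p\ge6$. That requirement with $p=2$ already implies \eqref{mom}. Indeed, each $S_j^\om\chi$ with $j<m_1(\om)$ is a difference of two such sums, and Kac's formula applies. On the other hand, the fibres in \cite{DH} are more general than ours.
\end{remark}

The proofs use the following estimates, which we state for $\varphi$-mixing because we need them again in Section~5.

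\begin{lemma}\label{Lstop}
Let $\cF_0,\cA_1,\dots,\cA_n$ be $\sigma$-algebras, and let $\cF_k=\cF_0\vee\cA_1\vee\dots\vee\cA_k$. Assume that $\varphi(\cF_k,\bigvee_{i>k}\cA_i)\le\varphi\le1/100$ for all $k\ge0$. Let $Y_k$ be centered and $\cA_k$-measurable, with partial sums $T_k$.
\begin{itemize}
\item[(a)] If every sum of consecutive $Y_k$ has variance at most $b^2$, then $P(\max_k|T_k|>2x)\le2b^2/x^2$ for $x\ge10b$.
\item[(b)] If in addition $|Y_k|\le b$, then $P(\max_k|T_k|>21rb\mid\cF_0)\le30^{-r}$ for $r\in\mathbb N$, and $|\E[T_n|\cF_0]|\le45\varphi b$.
\item[(c)] Suppose instead that $|Y_k|\le b$ and that $\Var(\sum_{k\in I}Y_k)\le\sum_{k\in I}u_k$ for all intervals $I$, where $0\le u_k\le b^2$. Put $U=\sum u_k$. Cut $\{1,\dots,n\}$ into $p$ intervals, and let $M_i$ be the largest absolute value of an initial sum in the $i$-th one. Then, with an absolute constant $C_2\ge1$,
\[
\E\Big[\exp\Big(\frac1{C_2\beta}\sum_iM_i\Big)\Big|\cF_0\Big]\le\exp(p+U/\beta^2)\qquad\text{for }\beta\ge b .
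\]
\end{itemize}
\end{lemma}

\begin{proof}
We have $P(|T_n-T_k|>x\mid\cF_k)\le b^2/x^2+\varphi\le1/50$. Stopping when $|T_k|$ first exceeds $2x$ gives (a).

For $s\ge0$ let $\tau$ be the first $k>s$ with $|T_k-T_s|>20b$. By (a), $P(\tau\le n\mid\cF_s)\le1/50+\varphi\le1/30$. Iteration gives the first part of (b).

For the second part let $D=\max_s\|\E[T_n-T_s|\cF_s]\|_\infty$. The variable $T_{\tau\wedge n}-T_s$ is bounded by $21b$ and is $\bigvee_{i>s}\cA_i$-measurable. So its conditional and unconditional means differ by at most $42\varphi b$. Both means of $T_n-T_{\tau\wedge n}$ are at most $D/30$ in absolute value. Since $\E[T_n-T_s]=0$, we get $D\le42\varphi b+D/15$, as required.

For (c), refine the intervals into at most $p+U/\beta^2$ groups, each with $\sum u_k\le2\beta^2$. By (b), the maximum within a group, divided by $C_2\beta$, has conditional exponential moment at most $e$. Multiply these bounds.
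\end{proof}

If $U=nb^2$ and $p=1$, we may take $\beta=2C_2U/x$ for $x\le nb$, and we find
\begin{equation}\label{subg}
P\big(\max_k|T_k|>x\mid\cF_0\big)\le\exp\big(1-x^2/(4C_2^2nb^2)\big)\qquad\text{for all }x>0 .
\end{equation}

For $B>0$, let $X''$ be $X^{[1]}\mathbf 1_{\{|X^{[1]}|>B\}}$ minus its $\mu_\om$-mean. The \emph{truncation} $X'=X-X''$ is bounded and admissible.

\begin{proposition}\label{P1}
Let $X$ be admissible, let $\varphi(n)\to0$, and let $\varphi(g_0)\le1/100$. Assume the following.
\begin{itemize}
\item[(i)] There is $K$ such that, for a.e.\ $\om$, $\Var_{\mu_\om}(\sum_kY\circ F^k)\le K\sum_k\Var_{\mu_\om}(Y\circ F^k)$ whenever $k$ runs over a finite arithmetic progression of step $g_0+w$. Here $Y=X^{[w]}$, or else $w=1$ and $Y$ is a square integrable function of $X^{[1]}$.
\item[(ii)] For $X$ and for each of its truncations, $n^{-1}\Var_{\mu_\om}(S_n)$ converges a.s.\ to a constant.
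\end{itemize}
Then \emph{(I)} and \emph{(II)} hold, where $\Sigma^2$ is the limit in \emph{(ii)} for $X$.
\end{proposition}

\begin{proof}
Write $h=X^{[1]}$ and $\delta=\|h\mathbf 1_{\{|h|>B\}}\|_{L^2(\mu)}$, so that $\delta\to0$ as $B\to\infty$. Primes indicate quantities formed with $X'$ and $X''$. For an interval $I$, let $M_I$ be the largest absolute value of an initial sum over $I$. Let $\tilde S_I$ be the sum of the terms $X^{[w]}\circ F^k$ with $[k,k+w)\subset I$. It depends only on $(y_k)_{k\in I}$, and it is within a constant of $\sum_{k\in I}X_k$.

Apply \eqref{subg} to each $w$ and each progression, and add the sub-Gaussian norms. This gives
\begin{equation}\label{subg2}
\E\exp(c_BM_I'^{\,2}/|I|)\le2 .
\end{equation}
The same holds for $\tilde S'_I$ in place of $M_I'$, conditionally on $(y_k)_{k\le\min I-g_0}$.

\emph{The weak principle.} By \eqref{subg2}, the processes $n^{-1/2}S'_{\lfloor nt\rfloor}$ are tight, their limits are continuous, and their squares are uniformly integrable. Replace each increment by $\tilde S'_I$, omitting the first $n^{1/3}$ indices. This shows that any limit has independent increments. By (ii) it is $\Sigma'W$.

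By (i) and the ergodic theorem, $\limsup n^{-1}\Var(S_n'')\le C\delta^2$. Hence $\Sigma'\to\Sigma$ as $B\to\infty$. Lemma~\ref{Lstop}(a), applied on each progression, shows that $n^{-1/2}\max_{k\le n}|S''_k|$ is $O(\delta)$ in probability. This proves (I).

\emph{The blocks.} For large $r$ put $n=2^r$, $p=\lceil\log r\rceil$ and $\ell=\lfloor n/p\rfloor$. Let $d_\ell(\om)$ be the supremum over $l\ge\ell$ of the Prokhorov distance between $N(0,\Sigma^2)$ and the $\mu_\om$-law of $l^{-1/2}\tilde S_{[l^{1/3},l)}$. By (I), $d_\ell\downarrow0$ a.s. So by the ergodic theorem $\sum_{k<2n}d_\ell(\sigma^k\om)=o(n)$ a.s.

Fix a typical $\om$. Choosing the best of $\ell$ offsets, we cut $[n,2n)$ into at most $p+3$ blocks $I_i$. All but two have length $\ell$, the other two are shorter, and
\begin{equation}\label{good}
\sum_id_\ell(\sigma^{\min I_i}\om)=o(p).
\end{equation}
We do this for all large $r$ and number the blocks consecutively. Sums over $i$ will always refer to the blocks in a single interval $[n,2n)$.

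We first show that a.s., for all large $r$,
\begin{equation}\label{small}
\sum_iM''_{I_i}\le C\delta\sqrt{np}.
\end{equation}
We may assume that $\delta>0$. Let $\beta_r=\delta\sqrt{n/p}$, a sequence that grows geometrically. Then
\[
\sum_r(np)^{-1/2}\,n\int|h|\mathbf 1_{\{|h|>\beta_r\}}\,d\mu=\delta^{-1}\int|h|\sum_{r:\,\beta_r<|h|}\beta_r\,d\mu<\infty .
\]
So the values $|h|>\beta_r$ and their centerings contribute $o(\sqrt{np})$ a.s.

To the centered part with $B<|h|\le\beta_r$ we apply Lemma~\ref{Lstop}(c) on each progression. We take $\beta=b=C\beta_r$, and we have $U\le C\delta^2n$ for large $r$ by the ergodic theorem. Thus this part satisfies \eqref{small} outside an event of probability $Ce^{-2p}\le Cr^{-2}$. The Borel--Cantelli lemma gives \eqref{small}.

\emph{The coupling.} Let $T_i$ be $\tilde S_I$, where $I$ is the block $I_i$ with its first $\ell^{1/3}$ indices removed. Attach an independent uniform variable to each block. Let $\cG_i$ be generated by the coordinates and the uniform variables up to the end of $I_i$.

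The conditional quantile transform of $T_i$ given $\cG_{i-1}$ yields a $\cG_i$-measurable standard normal variable $Z_i$ that is independent of $\cG_{i-1}$. Using independent bridges, we build a Brownian motion $W$ with increments $|I_i|^{1/2}Z_i$ over the blocks. Put
\[
e_i=\ell^{-1/2}\big|T_i-\Sigma|I_i|^{1/2}Z_i\big| .
\]

Fix $\ve>0$ and $B$, and let $\lambda=3/\ve$. For every $A>0$,
\[
e_i\le\min(e_i,2A)+(\ell^{-1/2}|T'_i|-A)_++(\Sigma|Z_i|-A)_++2\ell^{-1/2}M''_{I_i}.
\]
By \eqref{subg2} we can fix $A$ so large that, given $\cG_{i-1}$, the second and third terms have exponential moments of order $\lambda$ at most $3/2$. Each of their sums then exceeds $\ve p$ with probability at most $Ce^{-2p}$.

The conditional law of $T_i$ is within $\varphi(\lfloor\ell^{1/3}\rfloor)$ of its unconditional law in total variation. By \eqref{good} and the continuity of quantiles, $\E[\min(e_i,2A)|\cG_{i-1}]\le a_i$ for nonrandom $a_i$ with $\sum_ia_i=o(p)$. Hence $\E\exp(\lambda\sum_i\min(e_i,2A))\le e^{o(p)}$, and the first terms satisfy the same tail bound. Together with \eqref{small}, we get $\sum_ie_i\le C(\ve+\delta)p$ for all large $r$, a.s.

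Finally, $T_i$ differs from the full sum over $I_i$ by at most $C_B\ell^{1/3}+M''_{I_i}$. By \eqref{subg2} and Borel--Cantelli, all the $M'_{I_i}$ and all the oscillations of $W$ on the blocks are eventually at most $\ve\sqrt{np}$. So the oscillation of $S_k-\Sigma W_k$ on $[n,2n]$ is eventually at most $C(\ve+\delta)\sqrt{np}$. The coupling does not depend on $\ve$ or $B$. Summing over $r$ gives (II).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Fix $g_0$ with $\psi(g_0)\le\min(\psi_0,1/100,1/(2C_1))$. Theorem~\ref{T1} gives assumption (i) of Proposition~\ref{P1}. It remains to prove that the variance converges for every admissible $X$, and to characterize the case $\Sigma=0$. All norms below are in $L^2(\mu_\om)$.

Suppose that $[0,n)$ is cut into $p$ intervals $I$. For each $w\ge2$, at most $wp$ of the terms $X^{[w]}\circ F^k$ are missing from $\sum_I\tilde S_I$. Applying Theorem~\ref{T1} on $g_0+w$ progressions, we get
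\[
\Big\|S_n-\sum_I\tilde S_I\Big\|\le C\sum_{w\ge2}\vartheta^w\sqrt{(g_0+w)wp}\le C\sqrt p .
\]
Let $v_N(\om)=\|\tilde S_{[0,N)}\|^2$ and $\bar v_N=\int v_N\,d\bP$. The same argument shows that $\bar v_N\le CN$.

Take $N\ge g\ge g_0$ and an offset $s\in[0,N+g)$. Starting at $s$, cut $[0,n)$ into intervals of lengths $N$ and $g$ alternately. The incomplete pieces at the two ends contribute $o(\sqrt n)$ a.s. By Theorem~\ref{T1}, the variance of the sum over the long intervals is within a factor $1\pm C_1\psi(g)$ of $\sum v_N(\sigma^k\om)$, where $k$ runs over their left endpoints. The variance of the sum over the short intervals is at most twice the corresponding sum of $v_g$.

Take the root mean square over $s$ and apply the ergodic theorem. We find that a.s.\ every limit point of $n^{-1/2}\|S_n\|$ lies between the two numbers
\begin{equation}\label{sand}
\frac{\big((1\pm C_1\psi(g))\bar v_N\big)^{1/2}\pm\big((2\bar v_g)^{1/2}+C\big)}{(N+g)^{1/2}},
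\end{equation}
where the two signs agree. These numbers are not random, and their difference tends to zero as $N\to\infty$ and then $g\to\infty$. So the limit $\Sigma$ exists.

If $\Sigma=0$, then \eqref{sand} with $g=g_0$ shows that $\bar v_N$ is bounded. Hence $S_N$ is bounded in $L^2(\mu)$, and any weak limit $u$ of its Ces\`aro means satisfies $X=u-u\circ F$. The converse follows from the ergodic theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
By Lemma~\ref{Lind}, Theorem~\ref{T2} applies to $\hat\chi$, with some constant $\hat\Sigma$. Let $\om\in E$, and let $k_n$ be the number of returns to $E$ up to time $n$. Then $k_n/n\to\bP(E)$ a.s.

By \eqref{mom}, the largest partial sum within the $k$-th excursion is $o(\sqrt k)$ a.s. So $S_n^\om\chi$ differs from the induced sum at time $k_n$ by $o(\sqrt n)$. This gives (I) with $\Sigma^2=\bP(E)\hat\Sigma^2$. It also gives (II), because $W_{k_n}-W_{n\bP(E)}=o(\sqrt{n\log\log n})$ by Strassen's functional law of the iterated logarithm. For $\om\notin E$ we start at the first visit to $E$.
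\end{proof}

\section{The exact rate for $\varphi$-mixing sequences}

In this section $\Om$ is a single point, and $(X_k)_{k\in\mathbb Z}$ is a centered, strictly stationary sequence with $\E X_0^2<\infty$. We recall from \cite[Section~18.2]{IL} that if $\varphi(n)\to0$, then either $\Var(S_n)$ is bounded, or $\Var(S_n)\to\infty$ and $\Var(S_n)/n$ is slowly varying.

\begin{theorem}\label{T4}
Let $q(n)$ be positive and nonincreasing, and let $I(q)=\sum_{n\ge2}q(n)/(n\sqrt{\log n})$.
\begin{itemize}
\item[(a)] If $I(q)<\infty$, then every such sequence with $\varphi(n)\le q(n)$ satisfies the conclusions of Theorem~\ref{T2}.
\item[(b)] If $I(q)=\infty$, there is such a sequence with $\varphi(n)\le q(n)$ for all $n$, $\varphi(n)\to0$ and $\Var(S_n)\to\infty$, for which $S_n/\|S_n\|_2$ converges along a subsequence to a centered Poisson variable.
\end{itemize}
\end{theorem}

By condensation, $I(q)<\infty$ if and only if $\sum_m2^{m/2}q(2^{2^m})<\infty$. Part (a) rests on the following substitute for Theorem~\ref{T1}.

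\begin{lemma}\label{Lphi}
There are absolute constants $c,C,M_0>0$ with the following property. Let $M\ge M_0$ and $\varphi\le c/\sqrt M$. Let $(\xi_k)$ be centered and stationary, with $\E\xi_0^2=1$ and $\varphi(1)\le\varphi$. Then
\[
\big|2^{-J}\Var(\xi_1+\dots+\xi_{2^J})-1\big|\le C\big(\varphi\sqrt M+M^{-1/12}\big)\qquad\text{for }0\le J\le M .
\]
\end{lemma}

\begin{proof}
Let $K\in[1,2^M]$ be the supremum of $2^{-J}\Var(\xi_1+\dots+\xi_{2^J})$ over all such $J$ and all such sequences. By binary expansion, a sum of $n\le2^M$ consecutive values of any function $G(\xi_k)$ has variance at most $12Kn\Var G(\xi_0)$. For $0\le j<M$ put
\[
U_j=2^{-j/2}\sum_{-2^j<k\le0}\xi_k,\qquad V_j=2^{-j/2}\sum_{0<k\le2^j}\xi_k .
\]
The quantity to be estimated is $|\sum_{j<J}\E U_jV_j|$. It suffices to prove that
\begin{equation}\label{goal}
\sum_{j<M}|\E U_jV_j|\le CK\big(\varphi\sqrt M+M^{-1/12}\big),
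\end{equation}
since this also forces $K\le2$.

Let $\theta=M^{1/8}$. Write $U_j=U_j^s+U_j^b$ by splitting each $\xi_k$ at the level $2^{j/2}\theta$ and centering both parts. Write $V_j=V_j^s+V_j^b$ in the same way, at the level $2^{j/2}\theta^2$. Summing geometric series, we get
\begin{equation}\label{big}
\sum_j\|U_j^b\|_1\le C/\theta,\qquad\sum_j\|V_j^b\|_1\le C/\theta^2 .
\end{equation}
By Lemma~\ref{Lstop}(b), there is $\Lambda\le C\sqrt K\theta\log M$ with $\|U_j^s\mathbf 1_{\{|U_j^s|>\Lambda\}}\|_2\le\sqrt KM^{-2}$. Consequently
\begin{equation}\label{two}
\E\max_j|U_j|\le C\sqrt K\theta\log M,\qquad\sum_j|\E U_j^sV_j^b|\le CK\theta^{-1}\log M .
\end{equation}

\emph{The terms $\E U_jV_j^s$.} For real numbers $c_j$, write $\sum_jc_jV_j^s=\sum_kY_k$, where $Y_k$ is a centered function of $\xi_k$. Geometric summation gives $|Y_k|\le C\theta^2\|c\|_\infty$.

For $k\in(2^{i-1},2^i]$ this function does not depend on $k$, and its $L^2$-norm is at most $\sum_{j\ge i}|c_j|2^{-j/2}$. Split any interval of indices into its intersections with these ranges. By Young's convolution inequality, the variances of the corresponding sums add up to at most $CK\|c\|_2^2$. Repeated halving shows that the variance of the whole sum is larger by at most the factor $(1+2\sqrt\varphi)^{\lceil\log_2M\rceil}\le C$.

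Let $\cF_0$ be generated by $(\xi_k)_{k\le0}$. By Lemma~\ref{Lstop}(b), almost surely, for all $c$,
\[
\Big|\sum_jc_j\E[V_j^s|\cF_0]\Big|\le C\varphi\big(\sqrt K\|c\|_2+\theta^2\|c\|_\infty\big).
\]
Take $c_j=\pm U_j$ with suitable nonrandom signs, and integrate. By \eqref{two},
\[
\sum_j|\E U_jV_j^s|\le CK\varphi\big(\sqrt M+\theta^3\log M\big)\le CK\varphi\sqrt M .
\]

\emph{The terms $\E U_j^bV_j^b$.} The centerings contribute at most $C\theta^{-3}$, as in \eqref{big}. At scale $j$ a lag $k$ occurs at most $k$ times, and only if $k<2^{j+1}$. So the rest is at most $4Q$, where
\[
Q=\sum_{k\ge1}\E\big[|\xi_0\xi_k|\,;\ k<2\theta^{-2}\min(\xi_0^2,\xi_k^2)\big].
\]
For $a\in\mathbb Z$ let $B_a=\{x:2^{a-1}<|x|\le2^a\}$, $p_a=P(\xi_0\in B_a)$ and $v_a=4^ap_a$. Then $\sum v_a\le4$, and
\[
Q\le\sum_{a,b}2^{a+b}q_{ab},\qquad q_{ab}=\sum_{k=1}^nP(\xi_0\in B_a,\ \xi_k\in B_b),\qquad n=\lfloor2\theta^{-2}4^{\min(a,b)}\rfloor .
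\]

Let $N_a$ and $N_b$ count the visits to $B_a$ and $B_b$ at the times $1,\dots,2n$. Both have mean at most $16\theta^{-2}$. Put $\delta=16\theta^{-2}+\varphi$, so that $\delta\le CM^{-1/4}\le1/2$. Conditioning at the successive visits gives
\[
P(N_b\ge r\mid\cF_0)\le\delta^r,\qquad P(N_a\ge r)\le2np_a\delta^{r-1},\qquad P(N_b\ge r)\le2np_b\delta^{r-1}.
\]
Hence $q_{ab}\le2\delta p_a$. Also $nq_{ab}\le\E[N_aN_b]\le\|N_a\|_4\|N_b\|_{4/3}\le Cnp_a^{1/4}p_b^{3/4}$. Thus
\[
2^{a+b}q_{ab}\le C\min\big(\delta v_a2^{b-a},\ (v_a+v_b)2^{(a-b)/2}\big).
\]
Use the first bound when $2^{b-a}\le\delta^{-2/3}$ and the second otherwise. We get $Q\le C\delta^{1/3}\le CM^{-1/12}$, which completes the proof of \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}(a)]
Let $n_m=2^{2^m}$ and $s(n)=n^{-1/2}\|S_n\|_2$. Cut the time axis into blocks of lengths $n_m-n_{m-1}$ and $n_{m-1}$ alternately. For large $m$, Lemma~\ref{Lphi} with $M=2^m$ applies to the sums over the long blocks and to the sums over the short blocks. So for every power of two $n\in[n_m,n_{m+1}]$,
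\begin{equation}\label{chain}
|s(n)-s(n_m)|\le\delta_ms(n_m)+Cn_m^{-1/4}s(n_{m-1}),\qquad\delta_m=C\big(2^{m/2}q(n_{m-1})+2^{-m/12}\big).
\end{equation}
We have $\sum\delta_m<\infty$. Hence $s(2^j)$ converges to some $\Sigma$, and $s(n)\le C\|X_0\|_2$ for all $n$, with $C$ depending only on $q$.

If $\Var(S_n)$ is bounded, then $\Sigma=0$ and $X_0$ is a coboundary. Otherwise $s$ is slowly varying, so $s(n_{m-1})\le n_m^{1/8}s(n_m)$ for large $m$. Then \eqref{chain} gives $\Sigma>0$, and slow variation gives $s(n)\to\Sigma$.

The same applies to any square integrable function of $X_k$, and along any arithmetic progression. This verifies (i) and (ii) of Proposition~\ref{P1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}(b)]
Replacing $q(n)$ by its minimum with $(\log(n+1))^{-1/2}$, we may assume that $q(n)\to0$. Put $q_m=q(2^{2^m})$ and $\delta_m=q_m-q_{m+1}$. Summation by parts gives $\sum_m2^{m/2}\delta_m=\infty$. For $m\ge2$ let $J_m=\{j:2^{m-2}\le j<2^{m-1}\}$. Let $w_k=1/k!$.

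\emph{The construction.} We define centered stationary sequences $Z^k$ with finite moments of all orders. Each $Z_t^k$ will be a function of independent innovations at the times in $(t-N_k,t]$. We start with $Z^0=0$, $N_0=0$ and $n_0=1$.

Suppose that $Z^{k-1}$ has been defined, and set $U_{j,t}=2^{-j/2}\sum_{t-2^j<u\le t}Z_u^{k-1}$. By finite dependence, $\sup_j\|U_{j,0}\|_4<\infty$. Choose $A>0$ with $2\sup_j\|U_{j,0}\|_4^2\le Aw_{k+1}$. Let $c_{j,t}$ be $U_{j,t}$ clipped to $[-A,A]$ and then centered.

Choose a finite set $\mathcal M_k$ of indices $m$, larger than all those used before, such that
\[
D:=\tfrac14\sum_{m\in\mathcal M_k}2^{m/2}\delta_m\ge3A/w_{k+1}.
\]
We take these indices so large that $2^j\ge N_{k-1}$ and $2A2^{-j/2}\le w_k/n_{k-1}$ for all $j\in J_m$, $m\in\mathcal M_k$. For such $j$ put $\ve_j=2^{-m/2}\delta_m/D$, so that $\sum\ve_j=1$. Define
\[
b_t^k=\sum_j\ve_j2^{-j/2}c_{j,t},\qquad Y_t^k=Z_t^{k-1}-b_t^k+w_{k+1}G_t^k,
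\]
where the $G_t^k$ are new independent standard normal variables.

Let us estimate the partial sums of $Y^k$. Those of $Z_t^{k-1}-2^{-j/2}U_{j,t}$ are bounded in $L^2$. The sequence $U_{j,t}-c_{j,t}$ has $L^2$-norm at most $\|U_{j,0}\|_4^2/A\le w_{k+1}/2$, and its covariances vanish at lags of at least $2^{j+1}$. So a sum of $n$ terms of $2^{-j/2}(U_{j,t}-c_{j,t})$ has norm at most $w_{k+1}\sqrt n$. We can therefore choose $n_k>\max(n_{k-1},k^2/w_k^2)$ with $\|S_{n_k}(Y^k)\|_2\le3w_{k+1}\sqrt{n_k}$.

Finally let
\[
Z_t^k=Y_t^k+\zeta_t^k,\qquad\zeta_t^k=w_k\sqrt{n_k}\,(\eta_t^k-1/n_k),
\]
where the $\eta_t^k$ are new independent Bernoulli variables with mean $1/n_k$. We take $N_k=N_{k-1}+\max2^j$, the maximum being over the scales of this layer.

\emph{The limit law.} Since $|b_t^k|\le w_k/n_{k-1}$, the limit $X_t=\lim_kZ_t^k$ exists a.s.\ and in $L^2$. Moreover,
\[
\|S_{n_k}(X)-S_{n_k}(\zeta^k)\|_2\le C\sqrt{n_k}\sum_{l>k}w_l=o(w_k\sqrt{n_k}).
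\]
The variable $S_{n_k}(\zeta^k)/(w_k\sqrt{n_k})$ is a centered binomial variable with parameters $n_k$ and $1/n_k$. This gives the Poisson limit. It also shows that $\Var(S_n)$ is unbounded, so $\Var(S_n)\to\infty$ once we know that $\varphi(n)\to0$.

\emph{The mixing rate.} Fix $n$ and two histories of all the innovations up to time $0$. It suffices to couple the two futures so that the values of $X_t$, $t\ge n$, agree with probability at least $1-q(n)$.

Let $k$ be the largest index with $N_{k-1}\le n/2$. In the layers below $k$ we use the same future innovations in both copies. Then the two copies of $Z_t^{k-1}$ agree for $t\ge n/2$. We treat the layers $l\ge k$ in order.

Suppose that the two copies of $Z_t^{l-1}$ agree for $t\ge n$. Then, for $t\ge n$, the copies of $c_{j,t}$ differ by at most $2A\mathbf 1_{\{t<n+2^j\}}$. Only scales with $2^j>n/2$ contribute. For $l=k$ this follows from the agreement after time $n/2$. For $l>k$ every scale satisfies $2^j\ge N_k>n/2$.

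The vectors $2^{-j/2}\mathbf 1_{[n,n+2^j)}$ have inner products $2^{-|j-j'|/2}$. So the scales in $J_m$ contribute at most
\[
6A\Big(\sum_{j\in J_m}\ve_j^2\Big)^{1/2}=3A\delta_m/D\le w_{l+1}\delta_m
\]
to the $\ell^2$-distance between the two copies of $(b_t^l)_{t\ge n}$. The total variation distance between two translates of the law of $(w_{l+1}G_t^l)_{t\ge n}$ is at most their $\ell^2$-distance divided by $w_{l+1}$. Use the same $\eta^l$ in both copies and couple the Gaussian variables maximally. Then the copies of $Z_t^l$ agree for all $t\ge n$, except with probability at most the sum of the contributing $\delta_m$.

Let $m_*$ be the smallest index for which $J_{m_*}$ contains some $j$ with $2^j>n/2$. Then $n\le2^{2^{m_*}}$. The total probability of failure is therefore at most $\sum_{m\ge m_*}\delta_m=q_{m_*}\le q(n)$. Hence $\varphi(n)\le q(n)$.
\end{proof}

\end{document}
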